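# Conformal universality for mated-walk triangulations, and Liouville Brownian motion on the UIPT

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that uniform loopless triangulations of the sphere converge to $\sqrt{8/3}$-Liouville quantum gravity (LQG) under Riemann uniformization. We also prove that simple random walk on the uniform infinite planar triangulation (UIPT) converges to Liouville Brownian motion. Both follow from a universality theorem for triangulations encoded by random walks with independent steps. It covers every $\gamma\in(0,2)$, and it treats uniformization, circle packing and random walk together.

## 1. Introduction

Duplantier and Sheffield end [DS11b] with "the outstanding open problem" of relating SLE and LQG to random planar maps. The precise conjecture is that a large random map, embedded conformally, converges to LQG [DS11a, DKRV16]. Its basic case is a uniform triangulation made of equilateral triangles.

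The best previous results are the following.

* For mated-CRT maps, which are defined from the continuum, the Tutte embedding converges [GMS21] and random walk converges to Liouville Brownian motion [BG22].
* Uniform triangulations converge under the Cardy embedding, which is defined by percolation [HS23].
* Tree-weighted maps ($\gamma=\sqrt2$) converge under the Tutte embedding [Hol26], and under circle packing and uniformization [HY26]. Holden lists other walk-encoded models as a future direction and expects most of her methods to carry over.
* FK maps with $0<q<4$ converge under uniformization of their flag triangulations [OAIa]. Convergence to Liouville Brownian motion is obtained for FK–Ising and tree-weighted maps in [OAIb, OAIc].
* The very recent preprint [HWWM26] concerns circle packings of uniform simple triangulations. I have not compared it with this paper in detail, and I claim no priority for circle packings of uniform triangulations.
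* For random walk on the UIPT, exponents such as the spectral dimension are known [GM21].

### The models

Let $S=(S^L,S^R)$ be a two-sided walk with $S_0=0$ and i.i.d. steps in $\{-1,0,1\}^2\setminus\{0\}$. Assume the steps have mean zero and nondegenerate covariance $\Sigma$. Define $\gamma\in(0,2)$ by writing their correlation as $-\cos(\pi\gamma^2/4)$.

For $\sigma\in\{L,R\}$, times $i\le j$ are *matched* if $S^\sigma_i=S^\sigma_j=\min_{[i,j]}S^\sigma$. We use the same word for continuous paths. The classes of matched times are the vertices of a plane tree with contour function $S^\sigma$. Let $v_i^\sigma$ be the vertex visited at time $i$.

Join $v_i^L$ to $v_i^R$ by an edge $e_i$, called a *rung*. Orient the surface so that the $L$-tree is on the left as time increases. The face between $e_{i-1}$ and $e_i$ is a triangle or, for a diagonal step, a quadrilateral.

Each quadrilateral is then either *split* by a diagonal or *collapsed*. Collapsing identifies two opposite corners and glues the four sides in pairs. The choice, including that of the diagonal, depends only on the step, with one exception: for $(-1,-1)$ it may also depend on which of the tree vertices $v^L_{i-1},v^R_{i-1}$ was first visited later. We require that no tree edge borders two collapsed faces.

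We call the resulting map $M$ a **mated-walk triangulation** if it is a.s. a locally finite loopless triangulation of the plane, and the degrees of the endpoints of $e_0$ have exponential tails. See [Bia21] for this way of presenting the bijections below.

1. **The loopless UIPT** ($\gamma^2=8/3$). Steps are uniform on $(1,0),(0,1),(-1,-1)$. At a diagonal step, identify the younger of $v^L_{i-1},v^R_{i-1}$ with the opposite corner. This is the bijection of [BHS23], and the degree bound is in [AS03].
2. **The uniform infinite bipolar-oriented triangulation** ($\gamma^2=4/3$). Steps are uniform on $(1,-1),(-1,0),(0,1)$. At a diagonal step, identify $v^R_{i-1}$ with $v^L_i$ [KMSW19]. Each vertex consists of one vertex from each tree, and both numbers of visits have geometric tails.
3. **Any step law, with every quadrilateral split.** Visits to a tree vertex have geometric tails. These models realize every $\gamma\in(0,2)$.

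We consider two embeddings $y$. The *uniformization* maps the surface made of equilateral triangles conformally onto $\mathbb C$ or $\mathbb D$.

For the *circle packing*, suppose that each vertex is enclosed by finitely many 2-cycles, as holds for the UIPT [AS03]. Collapsing the outermost 2-cycles to edges gives a simple triangulation, the *core*. It has a circle packing filling $\mathbb C$ or $\mathbb D$ [HeS95]. Send core vertices to centres and collapsed vertices to the corresponding tangency points.

In both cases put
$$y_n=\frac{y-y(v_0^L)}{y(v_n^L)-y(v_0^L)}.$$

### Results

Let $h$ be a $\gamma$-quantum cone with area measure $\mu$. Let $\eta$ be an independent whole-plane space-filling $\mathrm{SLE}_{16/\gamma^2}$, parametrized by $\mu$. Let $B$ be its left/right quantum boundary length process, with coordinates scaled to have covariance $\Sigma$. In Theorem 1 we embed so that $\eta(0)=0$ and $\eta(1)=1$.

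**Theorem 1.** *Let $M$ be a mated-walk triangulation. Let $y$ be its uniformization or, if $M$ has a core, its circle packing. Then the embedding a.s. fills $\mathbb C$, and the following hold jointly in law as $n\to\infty$.*

*(a) We have $n^{-1/2}S_{\lfloor nt\rfloor}\to B_t$ locally uniformly, and $y_n(v^L_{\lfloor nt\rfloor})\to\eta(t)$ uniformly on $\mathbb R$ in the spherical metric. The largest spherical diameter of a triangle tends to $0$.*

*(b) We have $n^{-1}\sum_v\delta_{y_n(v)}\to c\mu$ vaguely, for a constant $c>0$.*

*(c) Let $Z$ be simple random walk on $M$ from $v_0^L$. There are deterministic $a_n\asymp n$ such that the conditional law of $(y_n(Z_{\lfloor a_nt\rfloor}))_{t\ge0}$ given $S$ converges to the conditional law given $h$ of Liouville Brownian motion from $0$. Paths carry the local uniform topology.*

**Theorem 2.** *Take a uniform rooted loopless triangulation of the sphere with $n$ vertices. Uniformize it so that three uniformly chosen vertices go to $0,1,\infty$. Then the normalized counting measure on vertices converges in law to the area measure of the unit-area $\sqrt{8/3}$-quantum sphere, embedded with three independent quantum-typical points at $0,1,\infty$.*

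To my knowledge, Theorem 2 is new, as is Theorem 1(c) for the UIPT, even modulo time change. Theorem 1 also appears to be the first such result for combinatorial models with $\gamma<\sqrt2$. I do not prove that $a_n/n$ converges, and I say nothing about graph distances.

**Method.** We couple $S$ with $B$ and draw $M$ on the LQG surface, an idea from [GHS20] that is also used in [Hol26]. The Dirichlet energy of this drawing has a density bounded in $L^p$, with no logarithmic loss. As in [GMS21], the relevant quantity is $\mathrm{diam}^2/\mathrm{area}$ of the cell at a Lebesgue-typical point.

A zero–one law then replaces ergodic theory. It shows in turn that the limiting energy density is constant, that the limiting Beltrami coefficient vanishes, and that the limiting conductivity is scalar. None of the 2026 papers is used in the proofs.

**Conventions.** "W.h.p." means with probability tending to $1$ as $n\to\infty$. We write $D(z,r)$ for a disc, and $\mathcal E(u)=\sum_{vv'}(u(v)-u(v'))^2$ for the sum over edges.

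Let $T(v)$ be the set of $i$ such that $v$ is an endpoint of $e_i$. The construction has three elementary properties.

* Each edge of $M$ comes from at most three original edges, at most one of them a rung. Hence $|T(v)|\le\deg v\le C|T(v)|$.
* Any two times of $T(v)$ are joined within $T(v)$ by *links*, meaning pairs of matched or consecutive times.
* The vertices with $T(v)\subset(a,b)$, and the edges and triangles they span, depend only on the steps in $[a,b]$. Indeed, if such a vertex is a corner at a step $(-1,-1)$, then one of the two tree vertices being compared was first visited after $a$.

## 2. Continuum estimates

Until Section 5, $h$ is in the circle-average embedding. On $\mathbb D$ it is therefore a whole-plane Gaussian free field (GFF) with zero average on $\partial\mathbb D$, minus $\gamma\log|\cdot|$. Put $Q=2/\gamma+\gamma/2$. We use the following known facts.

**(C1) Mating of trees** [DMS21, Theorems 1.9, 1.11 and §8.2]. The process $B$ is a Brownian motion, and it determines $(h,\eta)$ up to rotation and scaling. The law of the decorated surface is invariant under re-rooting at a fixed time and under adding a constant to $h$. We have $\eta(s)=\eta(t)$ exactly when $s,t$ are joined by a finite chain of $B$-matches. Also $\eta(\pm\infty)=\infty$, and a fixed point $z$ is a.s. visited at a single time $t_z$. The law of the unparametrized curve is invariant under similarities.

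**(C2) Locality** [DMS21; GMS19, §2]. For $I=[a,b]$, let $U_I$ be the open set of points visited only during $(a,b)$. The increments of $B$ on $I$ determine the decorated surface $\eta(I)$. Thus, if two copies have the same increments on $I$ and $I+s$ respectively, then $\eta(t)\mapsto\eta'(t+s)$ is a conformal map $U_I\to U'_{I+s}$.

Conversely, $\eta$ is generated by an imaginary-geometry GFF $h^{\rm IG}$, independent of $h$. The restrictions of $h$ and $h^{\rm IG}$ to an open set determine the segments of $\eta$ in that set, their durations, and the increments of $B$ along them. This dependence commutes with translations, rotations and scalings.

**(C3) Regularity.** There is $\beta=\beta(\gamma)>1$ such that, for each $\xi>0$, the following hold with probability at least $1-C_\xi r^{1/\beta}$.

1. We have $s^\beta\le\mu(D(z,s))\le s^{1/\beta}$ for $|z|\le3/4$ and $s\le r$. Also $\mu(D(0,1/r))\le r^{-\beta}$.
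2. Every segment of $\eta$ in $\mathbb D$ of diameter $d\le r$ contains a disc of radius $d^{1+\xi}$.
3. Between its first and last visits to $D(0,r)$, the curve stays in $\mathbb D$.

Item 1 follows from the standard moment bounds [DS11a, BP24]. Item 2 is [GHM20, Proposition 3.4 and Remark 3.9]. Item 3 follows from item 2 and [HS18, Proposition 6.2]. By scaling, the small-scale bounds in items 1 and 2 hold a.s. on any bounded set once $r$ is small.

In the next three lemmas, $z$ lies in a fixed compact set $K\subset\mathbb D\setminus\{0\}$. Exponents depend only on $\gamma$, and constants $C$ do not depend on $z,\delta,m,n$. Put $w_0=1/2$ and $D_0=D(w_0,1/8)$.

**Lemma 3 (zooming).** *For $\delta\in(0,1)$ there is an $h$-measurable map $\psi(w)=z+r(w-w_0)$ with the following property. Put*
$$\tilde h=h\circ\psi+Q\log r-\gamma^{-1}\log\delta,\qquad\tilde\eta=\psi^{-1}\circ\eta .$$
*Then, viewing curves without parametrization, for every event $E$,*
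$$\mathbb P[(\tilde h|_{D_0},\tilde\eta)\in E]\le C\,\mathbb P[(h|_{D_0},\eta)\in E]^c+C\delta .$$

Quantum areas for $\tilde h$ are those for $h$ divided by $\delta$.

*Proof.* Fix $r_0$ with $D(z,2r_0)\subset\mathbb D\setminus\{0\}$ for all $z\in K$. Write $h_s(z)$ for the circle average. Except with probability $C\delta$, we have $h_{r_0}(z)+Q\log r_0>\gamma^{-1}\log\delta$. In that case let $r$ be the largest $s<r_0$ at which equality holds.

Inside $D(z,r_0)$, the circle averages form a Brownian motion in $\log(1/s)$, independent of the scale-invariant lateral part of the GFF. By the strong Markov property, $\tilde h$ on $D(w_0,1)$ is a whole-plane GFF with zero average on the boundary circle, plus an independent harmonic function bounded by $\gamma\log2$. The curve $\tilde\eta$ is independent of $\tilde h$ and has the law of $\eta$.

On $D(w_0,1/4)$, each of $h$ and $\tilde h$ is therefore a zero-boundary GFF plus an independent harmonic function. The supremum of that function on $D(w_0,1/5)$ has a Gaussian tail. If both suprema are at most $a$, the difference of the two functions on $D_0$ extends to a compactly supported function of Dirichlet norm at most $Ca$. Cameron–Martin and Cauchy–Schwarz bound the left side by
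$$C\delta+Ce^{-ca^2}+Ce^{Ca^2}\,\mathbb P[(h|_{D_0},\eta)\in E]^{1/2}.$$
Optimize over $a$. ∎

**Lemma 4.** *There is $c_0\in(0,1/(6\beta)]$ such that, for $\varepsilon>0$ and $m\le\sqrt n$, the following hold with probability at least $1-Cm^{-c_0}$.*

* *Every segment of duration $1/n$ through $z$ satisfies $\mathrm{diam}^2\le m^\varepsilon\,\mathrm{area}$.*
* *Every connected union of at most $m^{c_0}$ segments of duration $1/n$ that contains $z$ is visited only within time $m/(2n)$ of $t_z$.*

*Proof.* Apply Lemma 3 with $\delta=m/n$. It suffices to work in the cone near $w_0$, with segments of duration $1/m$, using events determined by $(h|_{D_0},\eta)$. Put $a=1/(3\beta)$. By (C3), the following hold outside an event of polynomially small probability, with exponent independent of $\xi$.

A segment of duration at most $3/m$ meeting $D(w_0,1/16)$ has diameter less than $m^{-a}$. Otherwise it would contain a disc of radius $m^{-2a}$, whose mass is at least $m^{-2/3}$.

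Such a segment of duration $1/m$ has diameter at least $m^{-\beta}$. Hence $\mathrm{diam}^2/\mathrm{area}\le m^{2\beta\xi}$, and we take $\xi=\varepsilon/(2\beta)$.

A chain of $m^{a/2}$ segments from $w_0$ stays in $D(w_0,m^{-a/2})$. Between its first and last visits to that disc, $\eta$ stays in $D(w_0,m^{-a/4})$, whose mass is less than $1/2$. ∎

**Lemma 5.** *Let $q_m$ be a $[0,1]$-valued functional of the increments of a path on $[0,3m]$, whose Brownian mean decays faster than every power of $m$. Given $(h,\eta)$, let $t$ be uniform on $[t_z-2m/n,\,t_z-m/n]$. After decreasing $c_0$, independently of $q_m$,*
$$\mathbb E\,q_m(\sqrt n\,B_{t+\cdot/n})\le Cm^{-c_0}\qquad(m\le n^{1/4}).$$

*Proof.* Zoom with $\delta=m^2/n$. The functional becomes a function $q(t)$ of the increments on $[t,t+3/m]$. Let $E$ be the event that either $\eta([t_{w_0}-3/m,t_{w_0}+3/m])\not\subset D_0$, or the average of $q$ over $[t_{w_0}-2/m,t_{w_0}-1/m]$ exceeds $1/m$. This event is determined by $(h|_{D_0},\eta)$.

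In the cone, (C3) bounds the probabilities of the first alternative and of $|t_{w_0}|>m$ by $Cm^{-c}$. Markov's inequality gives
$$\mathbb P[E]\le Cm^{-c}+m^2\,\mathbb E\int_{-m-2}^{m}q(t)\,dt\le Cm^{-c}.$$
Now apply Lemma 3. ∎

## 3. A coupling

A *block* is an interval $[jm,(j+1)m]$ with $j\in\mathbb Z$ and $m$ a power of $2$. The *bridge* of a path on a block is the path minus its linear interpolation. The next lemma is a weak form of the Komlós–Major–Tusnády dyadic scheme. We prove it because we need property (b).

**Lemma 6.** *Fix $\varepsilon\in(0,1/2)$. For each power of two $N$, one can couple $S$ with a Brownian motion $W$ of covariance $\Sigma$, with i.i.d. pieces on the blocks of length $N$, so that the following hold for each dyadic $m\le N$.*

*(a) On a given block of length $m$, the two bridges differ by at most $m^\varepsilon$, except with probability $Ce^{-m^c}$. For $m=N$ the same holds for the total increments. The constants do not depend on $N$.*

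*(b) The increments of $S$ over the blocks of length $m$ are independent of the bridges of $W$ on those blocks. Given these increments and $W$, the pieces of $S$ in the blocks are independent. The law of each depends only on its own increment and its own $W$-bridge.*

*Proof.* We first use a standard heat-flow transport. Suppose a probability density $f$, relative to the standard Gaussian, satisfies $|f-1|\le\alpha\le1/2$. Then the two laws can be coupled within distance $\pi\alpha$. Indeed, the Ornstein–Uhlenbeck evolution $P_tf$ is transported by the velocity field $-\nabla\log P_tf$. Its norm is at most $2\alpha e^{-t}(1-e^{-2t})^{-1/2}$, which integrates to $\pi\alpha$.

Put $\zeta=\varepsilon/20$. By the local limit theorem for moderate deviations [Ric58], $\mathbb P[S_m=x]$ equals its Gaussian approximation times $1+O(m^{-1/2+6\zeta})$. This holds for $x$ in the appropriate lattice coset with $|x|\le2m^{1/2+2\zeta}$.

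Condition on $S_{2m}=s$, where $|s|\le m^{1/2+\zeta}$. Add to $S_m-s/2$ a uniform point of a fundamental cell of the lattice. The resulting density is that of $N(0,m\Sigma/2)$ times $1+O(m^{-1/2+6\zeta})$ on $D(0,m^{1/2+2\zeta})$. Both laws give mass at most $Ce^{-cm^{4\zeta}}$ to the complement. So $S_m-s/2$ can be coupled with that Gaussian within $Cm^{6\zeta}$, except with probability $Ce^{-cm^{4\zeta}}$. For other $s$ use any coupling. Couple $S_N$ with $W_N$ in the same way.

Given $W$, sample $S$ from the largest blocks downwards. Sample each midpoint from the above coupling, given the block's $S$-increment and the midpoint of its $W$-bridge. These Gaussian midpoints are independent, so $S$ has the correct law and (b) holds.

For (a), take a union bound over sub-blocks longer than $m^{\varepsilon/2}$. Their midpoint errors contribute $O(m^{6\zeta}\log m)$ at any time. Shorter blocks contribute $O(m^{\varepsilon/2})$, again outside an event of stretched-exponentially small probability. ∎

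## 4. Energy and capacity

Fix $p=4\beta$ and $\varepsilon>0$ with $60p\varepsilon<c_0$. Let $N$ be the largest power of two below $n/\log n$. Let $\theta$ be uniform on $[0,N]$ and independent of $(h,\eta)$. Put
$$W_t=\sqrt n\,(B_{(t+\theta)/n}-B_{\theta/n}),\qquad\eta_n(t)=\eta((t+\theta)/n).$$
Sample $S$ from $W$ by Lemma 6. Define *cells*, their diameters, and a drawing of $M$ by
$$H_k=\eta_n([k,k+1]),\qquad d_k=\operatorname{diam}H_k,\qquad X(v)=\eta_n(\min T(v)).$$
As in Lemma 4, w.h.p. all cells meeting a given bounded set satisfy
$$d_k\le n^{-1/(3\beta)},\qquad d_k^2\le n^\varepsilon\operatorname{area}H_k.\tag{1}$$

### The regularity scale of a cell

Integers $i\le j$ are *near-matched at scale $m$* if, for some $\sigma$,
$$\max(W_i^\sigma,W_j^\sigma)-\min_{[i,j]}W^\sigma\le m^{2\varepsilon}.$$
An interval $J$ is *$m$-regular* if the following hold.

* **(R1)** The increments of $S$ and $W$ between integers of $J$ differ by at most $m^{2\varepsilon}/10$. The oscillation of $W$ on unit subintervals is also at most $m^{2\varepsilon}/10$.
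* **(R2)** Each integer of $J$ is near-matched with at most $m^{5\varepsilon}$ integers of $J$.
* **(R3)** We have $|T(v)|\le m^\varepsilon$ whenever $T(v)$ lies in the interior of $J$.

For dyadic $m\le n^{1/4}$, the *window* $J_m(k)$ is the block of length $m$ containing $[k,k+1]$, together with its two neighbours. Also put $J_n(k)=J_*=[-n\log n,n\log n]$.

A dyadic scale $m$ is *admissible* for $k$ if $J_m(k)$ is $m$-regular and the following holds.

* **(G)** We have $d_k^2\le m^\varepsilon\operatorname{area}H_k$. Any connected union of at most $m^{c_0}$ cells that includes $H_k$ uses only cells $H_l$ with $|l-k|\le m/2+1$.

Fix a large constant $m_0$. Let $m_k$ be the least dyadic $m\in[m_0,n^{1/4}]$ such that all dyadic scales in $[m,n^{1/4}]$ are admissible. If there is none, put $m_k=n$. Define $F_n=m_k^{14\varepsilon}$ on $H_k$.

**Lemma 7.** *W.h.p., $J_*$ is $n$-regular, and $|T(v)|\le n^\varepsilon$ for every $v$ with a time in $J_*$. For each compact $K\subset\mathbb C$, the norms $\|F_n\|_{L^p(K)}$ are tight.*

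*Proof.* Fix $i$ and $\sigma$. From any later time near-matched with $i$ in coordinate $\sigma$, the path has probability at least $c$ of falling below $W^\sigma_i-m^{2\varepsilon}$ within time $m^{4\varepsilon}$. After that, no time is near-matched with $i$ in that coordinate. The same holds backwards. So (R2) fails at $i$ with probability at most $Ce^{-cm^\varepsilon}$. Together with Lemma 6(a) and the degree tail, a union bound proves the first assertion.

Call a window of scale $m$ *good* if both of the following hold.

1. The increments of $W$ over its three blocks are at most $\sqrt m\log m$, its unit oscillations are at most $m^\varepsilon$, and (R2) holds.
2. The bridge bound of Lemma 6(a) holds on its three blocks, and (R3) holds.

Condition 1 depends only on $W$ and fails with superpolynomially small probability. Condition 2 depends only on the steps of $S$ in the window and on the three $W$-bridges. It fails with probability at most $Ce^{-m^c}$.

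Let $\mathcal G$ be the event that the bounds of Lemma 6(a) hold on all blocks of length in $(n^{1/4},N]$ meeting $2J_*$, and that $\eta_n^{-1}(\mathbb D)\subset J_*$. It holds w.h.p. First take $K\subset\mathbb D\setminus\{0\}$ and $z\in K$, and let $H_k$ be the cell containing $z$.

The *discrepancy* of a block is the distance between the increments of $S$ and $W$ over it. It is at most half the discrepancy of the parent block plus the bridge error of the parent. Suppose $\mathcal G$ holds and the windows of $k$ at all dyadic scales in $(m,n^{1/4}]$ are good. Then the three blocks of $J_m(k)$ have discrepancy at most $Cm^\varepsilon$. If $J_m(k)$ is also good and $m\ge m_0$, then it is $m$-regular.

Define a functional of $W$ on a window by
$$q_m=1\wedge\Big(\mathbf 1_{\{\text{1 fails}\}}+\sum_s\mathbb P[\text{2 fails}\mid S\text{-increments}=s,\ W\text{-bridges}]\Big).$$
Here $s$ ranges over the possible triples of increments of size at most $2\sqrt m\log m$. Each has probability at least $e^{-C\log^2m}$. By the independence in Lemma 6(b), the mean of each summand is at most $Ce^{C\log^2m-m^c}$. So $q_m$ satisfies the hypothesis of Lemma 5.

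Now condition on $(h,\eta,\theta)$. By Lemma 6(b), the conditional probability that $\mathcal G$ holds and $m$ is the largest scale with a window that is not good is at most $q_m(W|_{J_m(k)})$. Because $\theta$ is uniform, this window is positioned as in Lemma 5. Applying Lemmas 4 and 5 and summing over scales gives
$$\mathbb P[\mathcal G,\ m_k>m]\le Cm^{-c_0}\qquad(m\le n^{1/4}).$$
Since $14p\varepsilon<c_0/4$, it follows that $\mathbb E[F_n(z)^p;\mathcal G]\le C$. Integrate over $K$.

The definition of $m_k$ does not involve the choice of embedding. The argument is unchanged if the cone is rescaled by a fixed factor or re-rooted at time $1$, since $\theta$ remains uniform modulo $N$. The punctured unit discs of the resulting circle-average embeddings cover $\mathbb C$. This gives tightness for every $K$. ∎

### Vertices as unions of cells

Let $i<j$ be matched for $S^\sigma$. Let $P(i,j)$ consist of the $k\in[i,j)$ such that $[k,k+1]$ contains a time $t$ with
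$$W^\sigma_t=\min_{[i,t]}W^\sigma\quad\text{or}\quad W^\sigma_t=\min_{[t,j]}W^\sigma .$$
The two ends of an excursion above a running minimum have the same image under $\eta_n$. So the cells indexed by $P(i,j)$ have connected union, containing $\eta_n(i)$ and $\eta_n(j)$.

If $[i,j]$ lies in an $m$-regular interval, then (R1) gives
$$W_i^\sigma,\ W_j^\sigma,\ W_k^\sigma\le\min_{[i,j]}W^\sigma+m^{2\varepsilon}/2\qquad(k\in P(i,j)).\tag{2}$$
Thus every $k\in P(i,j)$ is near-matched with $i$, and $|P(i,j)|\le m^{5\varepsilon}$.

Let $P(v)$ be the union of the sets $P(i,j)$ over the matches of the tree vertices forming $v$, together with $i-1$ and $i$ for $i\in T(v)$. Put $H(v)=\bigcup_{k\in P(v)}H_k$. This set is connected, and for adjacent vertices the two sets share a cell.

**Lemma 8.** *(a) The largest spherical diameter of the sets $\eta_n(T(v))$ tends to $0$ in probability. Hence so does the largest spherical distance between the $X$-images of adjacent vertices.*

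*(b) Fix a compact set. W.h.p. the following holds for every cell $H_k$ meeting it, with $m=m_k$. At most $Cm^{5\varepsilon}$ vertices have $k\in P(v)$. For each of them, $T(v)$ lies in the interior of $J_m(k)$, and $|P(v)|\le Cm^{7\varepsilon}$.*

*Proof.* Fix $t$. With probability close to $1$, for a large $t'$, the set $\eta([-t-1,t+1])$ is at distance at least $1$ from $\eta(\mathbb R\setminus[-t'+1,t'-1])$. By Donsker's theorem, w.h.p. every match with an end in $[-t'n,t'n]$ lies in $J_*$.

Suppose $T(v)$ meets $[-tn,tn]$ and leaves $[-t'n,t'n]$. Follow links until the first exit. This gives a connected union of $O(n^{7\varepsilon})$ cells crossing distance $1$, which contradicts (1). So $T(v)\subset[-t'n,t'n]$. Then (1) and (2) show that $\operatorname{diam}H(v)\to0$ uniformly over such $v$. The remaining vertices have all their images near $\infty$ when $t$ is large. This proves (a).

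For (b), the relevant indices satisfy $|k|=O(n)$ in probability. If $k\in P(i,j)$, then a time in $[k,k+1]$ is a running minimum from $i$ or from $j$. By recurrence of $B^\sigma$, that end is also $O(n)$ in probability, uniformly. The previous paragraph then shows that $T(v)$ lies in the interior of $J_*$.

Now descend through the scales. If $T(v)$ lies in the interior of an $m'$-regular window of $k$, then $|P(v)|\le Cm'^{7\varepsilon}$ by (R3) and (2). The next scale $m''$ is either $m'/2$ or, when $m'=n$, at least $n^{1/4}/2$. In both cases $|P(v)|\le m''^{c_0}$. If $m''\ge m_k$, then (G) places $T(v)$ in the interior of $J_{m''}(k)$. So we reach the scale $m_k$.

Finally, each such $v$ has a time that is near-matched with $k$ or equal to $k+1$. Each time belongs to two vertices, so (R2) bounds their number. ∎

Define
$$\nu_n=\sum_{vv'}|X(v)-X(v')|^2(\delta_{X(v)}+\delta_{X(v')}),\qquad\mu_n(A)=\frac1n\sum_{v\in A}\deg v .$$

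**Proposition 9.** *(a) The measures $\nu_n$ are vaguely tight, and every subsequential limit is a.s. absolutely continuous.*

*(b) For each $R$ there are tight random constants $C_n$ such that w.h.p.*
$$\mu_n(A)^{1/2}\le C_n\,\mathcal E(u)$$
*whenever $A$ is connected, $u\ge1$ on $A$, and $u=0$ where $|X|\ge R$.*

*Proof.* (a) For an edge $vv'$ we have $|X(v)-X(v')|\le\operatorname{diam}H(v)+\operatorname{diam}H(v')$. Also
$$(\operatorname{diam}H(v))^2\le|P(v)|\sum_{k\in P(v)}d_k^2 .$$
By Lemma 8, the total amount charged to the cell $H_k$ is at most
$$Cd_k^2\sum_{v:\,k\in P(v)}\deg(v)\,|P(v)|\le Cm_k^{13\varepsilon}d_k^2\le C\int_{H_k}F_n .$$
This charging moves mass by $o(1)$. So every limit of $\nu_n$ is locally dominated by a weak $L^p$ limit of $CF_n$. Apply Lemma 7.

(b) Put $u_k=u(v_k^L)$. Let $\omega_k$ be the largest of the following differences:

* $|u_k-u_l|$, where $[k,k+1]$ and $[l,l+1]$ contain equal or $W$-matched times;
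* $|u_k-u(v)|$, where $k\in P(v)$.

We claim that, summing over cells that meet $\overline{D(0,R+1)}$,
$$\sum_km_k^{-11\varepsilon}\omega_k^2\le C\mathcal E(u).\tag{3}$$

Let $m=m_k$. The times to be compared with $k$ lie in $J_m(k)$, by (G) and Lemma 8. Apart from consecutive times, each is an integer $l$ for which $W^\sigma_k$ and $W^\sigma_l$ are within $m^{2\varepsilon}/2$ of the minimum between them, by (R1) or (2).

Each edge of the tree path from $v_k^\sigma$ to $v_l^\sigma$ is traversed next to a time $i$ between $k$ and $l$ with $S_i^\sigma\le\max(S_k^\sigma,S_l^\sigma)$. By (R1), such an $i$ is near-matched with $k$.

Let $o_i$ be the oscillation of $u$ on the endpoints of $e_{i-1},e_i,e_{i+1}$. By Cauchy–Schwarz, $\omega_k^2\le Cm^{5\varepsilon}\sum o_i^2$, where the sum is over $i\in J_m(k)$ near-matched with $k$. By (R2), a given $i$ occurs for at most $Cm^{5\varepsilon}$ cells with $m_k=m$. Since $\sum_io_i^2\le C\mathcal E(u)$, summing over the values of $m$ proves (3).

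Let $s$ be the diameter of the continuum $H(A)=\bigcup_{v\in A}H(v)$. By (C3),
$$\mu_n(A)\le C\mu(H(A))\le C_ns^{1/\beta}.$$
Choose a point $z_1$ at distance at least $s$ from $H(A)$, from which $H(A)$ subtends an angle of at least $\arctan(1/2)$. Pick a uniform ray from $z_1$ in this angle. Let $\ell$ be its part from $H(A)$ to $\partial D(0,R+1)$.

By (C1), the cells meeting $\ell$ are connected to one another through equal or matched times. Hence $1\le2\sum_{H_k\cap\ell\ne\emptyset}\omega_k$. For every $z\in H_k$, the probability that $\ell$ meets $H_k$ is at most $Cd_k/(s+|z-z_1|)$. Average over $\ell$, then use Cauchy–Schwarz, (3) and Hölder's inequality:
$$1\le C\mathcal E(u)\int_{D(0,R+2)}\frac{F_n(z)\,dz}{(s+|z-z_1|)^2}\le C\mathcal E(u)\,\|F_n\|_{L^p(D(0,R+2))}\,s^{-2/p}.$$
Since $2/p=1/(2\beta)$, this proves (b). ∎

## 5. A zero–one law

From now on we embed so that $\eta(0)=0$ and $\eta(1)=1$. Then $(h,\eta)$ is a function of $B$. Lemma 8 and Proposition 9 are unaffected by this random similarity.

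It suffices to prove Theorem 1 along a further subsequence of any given subsequence. We pass to deterministic subsequences freely. We use Skorokhod representation, so that $(B,\eta)$, the tight quantities and the error terms above all converge a.s.

Consider two copies of the coupled model that share the pieces of $(S,W)$ on all length-$N$ blocks inside $nI$. We allow a time translation by the multiple of $N$ nearest to $ns$. Since $N=o(n)$, in any joint limit (C2) gives a conformal map $\chi:U_I\to U'_{I+s}$.

For finite $n$, (C2) likewise gives conformal maps $\chi_n$. These converge locally uniformly to $\chi$, because the curves converge. By Lemma 8(a), the two triangulations eventually agree over any compact subset of $U_I$. On that part $X'=\chi_n\circ X$.

Let $\Phi$ be a random measurable function on $\mathbb C$, obtained from a subsequential limit of the model. Say that $\Phi$ is *local of spin $j$* if, in every joint limit of two such copies, the two versions $\Phi$ and $\Phi^*$ satisfy
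$$\Phi^*\circ\chi=(\chi'/|\chi'|)^j\,\Phi\quad\text{a.e. on }U_I .$$

**Lemma 10.** *A local function of spin $0$ is a.e. equal to a deterministic constant. A local function of spin $2$ vanishes a.e.*

*Proof.* Replacing $\Phi$ by $\Phi/(1+|\Phi|)$, assume $|\Phi|\le1$. Embed the surface $U_I$ in a way that depends measurably on the increments $B|_I$. Let $\Phi_I$ be $\Phi$ transported to this embedding by the spin rule.

By locality, $(B|_I,\Phi_I)$ is the same in both copies. Using translated copies, we see that its law depends only on $|I|$.

Partition $[-t,t]$ into intervals $I_1,\dots,I_r$. For each $i$, take a copy that shares the blocks in $nI_i$ with the original and is otherwise freshly sampled. These copies are independent of each other and of the original increments outside $n[-t,t]$. In the limit, the pairs $(B|_{I_i},\Phi_{I_i})$ and the outside increments of $B$ are therefore independent.

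So, given $B$, the restrictions of $\Phi$ to the sets $U_{I_i}$ are independent. For bounded $\varphi$,
$$\operatorname{Var}\Big(\int_{\eta([-t,t])}\varphi\,\Phi\ \Big|\ B\Big)\le\|\varphi\|_\infty^2\sum_i(\operatorname{area}\eta(I_i))^2 .$$
The right side tends to $0$ with the mesh. Thus $\Phi$ is a function of $B$. Since $(B|_I,\Phi_I)$ is independent of the outside increments, $\Phi_I$ is a function of $B|_I$. This function depends only on $|I|$.

By Fubini, for each $\delta$ and a.e. $t$, one fixed rule recovers $\Phi$ on $U_{[t,t+\delta]}$ from that segment of $\eta$ and the increments of $B$ along it. Take $t\in(t_z-\delta,t_z)$ and let $\delta\to0$. By (C2), for a.e. $z$, the Lebesgue value $\Phi(z)$ is a fixed measurable function $\Psi$ of the germ of $(h,h^{\rm IG})$ at $z$. By construction, rotating the germ through an angle $\vartheta$ multiplies $\Psi$ by $e^{ij\vartheta}$.

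In the circle-average embedding, the law of this germ is, for a.e. $z$, absolutely continuous with respect to that of the germ at $0$ of two independent whole-plane GFFs. The latter has trivial $\sigma$-field and rotation-invariant law. So $\Psi$ is a.s. a constant, and this constant is invariant under multiplication by every $e^{ij\vartheta}$. ∎

By Proposition 9(a), a limit $\nu$ of $\nu_n$ has a density. The identity $X'=\chi_n\circ X$ shows that the limit in the second copy is $\chi_*(|\chi'|^2\nu)$ on $U'_{I+s}$. So the density is local of spin $0$, and equals a finite constant $\Lambda$. Consequently, a.s.,
$$\limsup_n\mathcal E(\varphi\circ X)\le\Lambda\int|\nabla\varphi|^2\tag{4}$$
for all smooth $\varphi$ that are constant near $\infty$.

## 6. Convergence of the embeddings

Let $\mathsf M$ be $M$ for the uniformization, and the core for the circle packing. The core is a subgraph, so (4) holds for it too. The *image* of a subset of the surface means the set of $X$-values of the vertices of the triangles it meets.

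**Lemma 11.** *The following hold in $M$ and in its core.*

*(a) If $X(v_n)$ and $X(v_n')$ have the same limit in $\widehat{\mathbb C}$, then $v_n$ and $v_n'$ are joined by paths whose images shrink to that point.*

*(b) If the images of a sequence of Jordan curves shrink to a point, then so do the images of one of their two sides.*

*Moreover, when the core exists, the interiors of 2-cycles have uniformly small images.*

*Proof.* First consider $M$. For (a), we may assume that the rescaled times of the two vertices converge to $s\le t$ in $[-\infty,\infty]$. Then $\eta(s)=\eta(t)$. If $s=t$, follow the rungs and use Lemma 8(a).

Suppose next that $B^\sigma_s=B_t^\sigma$ and $B^\sigma>B_s^\sigma$ on $(s,t)$. The walk $S^\sigma$ skips no level. Its excursions above slightly higher levels therefore give discrete matches whose rescaled ends converge to $s$ and $t$. Follow the rungs to these ends.

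A general pair of finite times reduces to finitely many such pairs, by (C1) and the fact that Brownian local minima are distinct. For $(s,t)=(-\infty,\infty)$, use matches with one end very negative and the other very positive.

For (b), note that the images of vertices become dense in the sphere. Fix a small spherical disc about the limit point. By (a) and compactness, any two vertices with images outside this disc are eventually joined by a path whose image avoids the concentric disc of half the radius. They therefore lie on the same side of the curve.

Apply (b) to 2-cycles. If a 2-cycle does not enclose the root, its exterior has images near both $0$ and $\infty$, so its interior has small image. The 2-cycles enclosing the root lie in a finite submap whose law does not depend on $n$. This proves the last assertion. Statements (a) and (b) pass to the core by collapsing paths. ∎

For a function $u$ on the vertices of $\mathsf M$, let $\bar u$ be its extension to the embedded surface that is affine on each triangle. The affine structure is that of the equilateral triangle or of the triangle of centres, respectively. The next lemma is the classical length–area estimate.

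**Lemma 12.** *There is $G\ge0$ with $\int G^2\le C\mathcal E(u)$ such that, for every rectifiable curve $\ell$,*
$$\operatorname{osc}_\ell\bar u\le\int_\ell G\,ds+C\max_{vv'}|u(v)-u(v')|.$$

*Proof.* For the uniformization, take $G=|\nabla\bar u|$. Conformal invariance gives
$$\int|\nabla\bar u|^2=\mathcal E(u)/\sqrt3.\tag{5}$$

For the packing, consider the packed discs together with the inscribed discs of the triangles. They cover the surface, and each of the two families has disjoint interiors. The oscillations $o_D$ of $\bar u$ on these discs satisfy $\sum o_D^2\le C\mathcal E(u)$.

Put $G=\sum o_Dr_D^{-1}\mathbf 1_{2D}$, where $r_D$ is the radius. By duality and the maximal inequality, $\|\sum a_D\mathbf 1_{2D}\|_2\le C\|\sum a_D\mathbf 1_D\|_2$ for $a_D\ge0$. This gives the $L^2$ bound.

We have $\operatorname{osc}_\ell\bar u\le\sum_{D\cap\ell\neq\emptyset}o_D$. If $\ell$ meets $D$ and leaves $2D$, then $D$ contributes at least $o_D$ to the integral. The other discs meeting $\ell$ have radius at least $\operatorname{diam}(\ell)/4$, so their number is bounded. ∎

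We now prove Theorem 1(a) and (b).

**Step 1: the embedding fills $\mathbb C$.** Take $\varphi\in C_c^\infty(\mathbb C)$ equal to $1$ near $0$. The functions $\varphi\circ X$ have finite support, tight energy and vanishing edge increments. They equal $1$ w.h.p. on any fixed finite part of $M$.

On the event that the embedding fills $\mathbb D$, apply Lemma 12 to radial segments from $|w|=r$ towards $\partial\mathbb D$. It shows that the energy is w.h.p. at least $c/\log(1/r)$, for every $r<1$. By tightness, that event has probability zero.

**Step 2: compactness.** Embed $\mathsf M$ by $y_n$. Let $g_n(w)$ be the $X$-value of a vertex of a triangle containing $w$, and put $g_n(\infty)=\infty$. Then $g_n(0)\to0$ and $g_n(1)\to1$. We may assume that the closures of the graphs of $g_n$ converge in the Hausdorff metric on $\widehat{\mathbb C}^2$.

Given $\delta>0$, choose finitely many test functions such that any two points at spherical distance at least $\delta$ differ by at least $1$ under one of them. Apply (4) and Lemma 12 to these functions. The circles about a point $w$ with radii in $[r,\sqrt r]$ form a family whose modulus tends to infinity as $r\to0$. So for small $r$ and all large $n$, one of these circles has image of diameter at most $2\delta$.

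The exterior of that circle contains two of the points $0,1,\infty$, so its image is not small. By Lemma 11(b), the image of the interior is small. Large circles give the same conclusion at $w=\infty$.

Hence $g_n$ converges uniformly to a continuous surjection $g:\widehat{\mathbb C}\to\widehat{\mathbb C}$ fixing $0,1,\infty$. By Lemma 11(a), its fibres are connected.

**Step 3: quasiconformality.** Let $E,E'$ be disjoint compact sets. Apply (4) and Lemma 12 to functions equal to $0$ near $E$ and to $1$ near $E'$. This gives
$$\operatorname{mod}\{\text{curves from }g^{-1}E\text{ to }g^{-1}E'\}\le C\Lambda\operatorname{cap}(E,E').\tag{6}$$
Take $E$ to be a point and $E'$ a disc. The right side is zero. The left side would be positive if $g^{-1}E$ were a nondegenerate continuum. So $g$ is a homeomorphism.

Now (6) is the ring criterion for quasiconformality [Väi71, §36]. Thus $f=g^{-1}$ is quasiconformal, possibly reversing orientation. Since the oscillation of $g_n$ on triangles and packed discs tends to zero, their spherical diameters tend to zero.

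**Step 4: conformality.** Take two copies as in Section 5, with limits $f$ and $f^*$. The triangulations agree over compact subsets of $U_I$. So do their cores, by Lemma 11. The transition maps between the two embeddings converge locally uniformly to the homeomorphism $f^*\circ\chi\circ f^{-1}$.

For the uniformization the transition maps are conformal, and hence so is the limit.

For circle packings we use the theorem of He and Schramm [HeS96], which needs no degree bound. Suppose two sequences of packings of the same triangulated discs exhaust two bounded Jordan domains, and their radii tend to zero. Then any homeomorphic locally uniform limit of the induced maps is conformal. We apply this to a small disc in $f(U_I)$ and its image, using the subtriangulations inside edge cycles that approach the boundary.

In both cases it follows that
$$\Phi=\frac{\overline{f_z}\,f_{\bar z}}{|f_z|^2+|f_{\bar z}|^2}$$
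is local of spin $2$. By Lemma 10, $\Phi=0$. By Weyl's lemma and the normalization, $f(z)=z$ or $f(z)=\bar z$.

**Step 5: orientation.** The rung $e_0$ and the two ancestral lines of its endpoints form the oriented boundary of the faces with positive times. Parametrized by height, this path has image converging to the left and right boundaries of $\eta((-\infty,0])$. These form the oriented boundary of $\eta([0,\infty))$.

For both curves, the winding number about a point of the future, relative to a point of the past, is $1$. A reflection would change this sign. So $f$ is the identity.

We have shown that the spherical distance between $y_n(v)$ and $X(v)$ tends to zero uniformly in $v$. With Lemma 8(a), this proves Theorem 1(a).

By the ergodic theorem, $n^{-1}\sum_v\delta_{\min T(v)/n}$ converges to a positive constant times Lebesgue measure. Pushing forward by $\eta$ proves (b). In the same way,
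$$(y_n)_*\mu_n\to c_1\mu\tag{7}$$
for a constant $c_1>0$. ∎

## 7. Convergence of the random walk

The two embeddings are asymptotically equal, so we use the uniformization.

**Step 1: the limiting Dirichlet form.** Consider the forms $\varphi\mapsto\mathcal E(\varphi\circ y_n)$ on the separable space $C(\widehat{\mathbb C})$. Pass to a subsequence along which their infima over a countable base of balls converge jointly in law. After Skorokhod representation, they a.s. $\Gamma$-converge to a quadratic form $\mathcal Q$ [Dal93].

This means that $\liminf\mathcal E(\varphi_n\circ y_n)\ge\mathcal Q(\varphi)$ whenever $\varphi_n\to\varphi$ uniformly, and that the energies converge to $\mathcal Q(\varphi)$ for some such sequence, called a *recovery sequence*. By (5), (4) and smooth approximation,
$$\sqrt3\int|\nabla\varphi|^2\le\mathcal Q(\varphi)\le\Lambda\int|\nabla\varphi|^2.\tag{8}$$

Composition with a contraction of $\mathbb R$ decreases $\mathcal E$, so $\mathcal Q$ is Markovian. If $\varphi$ is constant on a set, a recovery sequence can be chosen constant there: compose with contractions that flatten a shrinking interval around that value.

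Suppose $\varphi$ is constant near the support of $\psi$. The recovery sequences can then be chosen $\mathcal E$-orthogonal. This gives $\mathcal Q(\varphi\pm\psi)\le\mathcal Q(\varphi)+\mathcal Q(\psi)$, and hence $\mathcal Q(\varphi,\psi)=0$.

So $\mathcal Q$ is strongly local, and it is closable by (8). The Beurling–Deny representation [FOT11, §3.2] and (8) give
$$\mathcal Q(\varphi)=\int\nabla\varphi\cdot A\nabla\varphi$$
for a measurable, symmetric, uniformly elliptic matrix field $A$.

For $\varphi\in C_c^\infty(U_I)$, recovery sequences may be taken to vanish off the support of $\varphi$. They therefore transfer between the two copies of Section 5. It follows that $\operatorname{tr}A$ is local of spin $0$, and that $A_{11}-A_{22}+2iA_{12}$ is local of spin $2$. By Lemma 10, $A=\varrho\,\mathrm{Id}$ for a deterministic $\varrho\in(0,\infty)$.

**Step 2: an exit-time bound.** Let $V$ be a set of vertices embedded in a fixed bounded region, and let $\tau_V$ be its exit time. Let $G$ be the Green function of the graph Laplacian in $V$, with pole $v$.

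By the maximum principle, $\{G\ge t\}$ is connected. Also $\mathcal E(G\wedge t)\le\mathcal E(G,G\wedge t)\le t$. Proposition 9(b) gives $\mu_n\{G\ge t\}\le Ct^{-2}$, where $C$ is random but independent of $n$. Therefore
$$\frac1n\mathbb E_v\tau_V=\int G\,d\mu_n\le\int_0^\infty\min(\mu_n(V),Ct^{-2})\,dt\le C\mu_n(V)^{1/2}.\tag{9}$$

**Step 3: exit laws and mean exit times.** Let $D$ be a disc, $\tau$ the exit time of $y_n(Z)$ from $D$, and $\varphi\in C_c^\infty(\mathbb C)$. Put
$$u_n(v)=\mathbb E_v[\varphi(y_n(Z_\tau))+\tau/n].$$
We claim that $\bar u_n$ converges uniformly to the continuous solution of
$$-\varrho\Delta u=c_1\mu\ \text{ in }D,\qquad u=\varphi\ \text{ outside }D.\tag{10}$$

Replacing $\varphi\circ y_n$ by $\varphi\circ X$ changes $u_n$ by $o(1)$, and we make this replacement. Then $u_n$ is bounded and has bounded energy, by the Dirichlet principle, (4) and (9).

To prove equicontinuity at $w$, replace $u_n$ by its discrete harmonic extension in $D\cap D(w,r_0)$. This does not increase the energy. By (7) and (9), it changes the function by little if $r_0$ is small.

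By (5), the new function has oscillation $O((\log1/r)^{-1/2})$ on some circle about $w$ with radius in $[r,\sqrt r]$. If $w\in D$, take $r$ so small that the circle lies in $D\cap D(w,r_0)$. If $w\notin D$, the circle meets the exterior of $D$, where the function is close to $\varphi(w)$. In either case the maximum principle bounds the oscillation inside the circle.

Let $u$ be a subsequential uniform limit. For $\psi\in C_c^\infty(D)$, take a recovery sequence $\psi_n$ supported in $D$, viewed as functions on vertices. Expand
$$\mathcal Q(\psi+tu)\le\liminf\mathcal E(\psi_n+tu_n)$$
and let $t\to0$ from both sides. This shows that $\mathcal E(u_n,\psi_n)\to\mathcal Q(u,\psi)$. On the other hand,
$$\mathcal E(u_n,\psi_n)=\int\psi_n\,d\mu_n\to c_1\int\psi\,d\mu .$$
So $u$ solves (10), which proves the claim.

Liouville Brownian motion is planar Brownian motion time-changed by the additive functional with Revuz measure $\mu$. It is continuous and does not explode [GRV16]. By (C3), $\mu$ has continuous Green potentials in discs, so the process is defined from every point, including $0$.

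The claim says that exit laws and mean exit times from discs converge, uniformly in the starting point, to those of this process run at a deterministic speed $\lambda\in(0,\infty)$.

**Step 4: convergence of paths.** Tile the plane by squares of side $r$, with $0$ interior to a square. From a point in a square, run the process until it leaves the concentric disc of radius $2r$, and repeat. Stop when one of these exit points lies outside $D(0,R)$.

Brownian exit laws do not charge the grid lines. So Step 3 gives convergence in law of the sequence of exit points, together with the conditional mean durations of the stages.

The elapsed time minus the sum of these means is a martingale. By the Markov property, the second moment of a duration is at most twice its mean times the largest mean exit time from its disc. So the variance of the martingale is at most twice that largest mean times the expected total duration. By (7) and (9), this tends to $0$ as $n\to\infty$ and then $r\to0$. The same holds for Liouville Brownian motion.

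During each stage the path moves by at most $4r+o(1)$. Letting $r\to0$ and then $R\to\infty$, we conclude that $y_n(Z_{\lfloor nt\rfloor})$ converges to Liouville Brownian motion at speed $\lambda$.

It remains to remove the dependence of $\lambda$ on the subsequence. Let $\tau_n$ and $\tau_\infty$ be the exit times from $\mathbb D$ of $y_n(Z)$ and of unit-speed Liouville Brownian motion. Define $a_n$ by the annealed identity
$$\mathbb Ee^{-\tau_n/a_n}=\mathbb Ee^{-\tau_\infty}.$$
Along each of our subsequences, $a_n/n\to1/\lambda$. Hence $a_n\asymp n$, and Theorem 1(c) holds along the full sequence. ∎

## 8. The sphere

We prove Theorem 2. Put $k=3(n-2)$. Let $\widehat S$ be a uniform walk of length $k$ from $0$ to $0$ in the quadrant, with the steps of Example 1. The rule of that example, with $e_0$ glued to $e_k$, produces a uniform rooted loopless triangulation with $n$ vertices [BHS23].

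The rescaled walk converges to a Brownian excursion $\widehat B$ in the quadrant [DuW20]. This excursion encodes the unit-area quantum sphere with a space-filling loop $\widehat\eta$ [DMS21, MS19]. Embed the sphere with $\widehat\eta(0)=\widehat\eta(1)=\infty$.

For $I=[\delta,1-\delta]$, the surface $\widehat\eta(I)$ is the same function of the increments on $I$ as in (C2). This is because, on bounded sets, the decorated sphere is absolutely continuous with respect to the decorated cone.

The law of the steps of $\widehat S$ in $kI$ has density at most $C_\delta$ with respect to i.i.d. steps. To see this, we use three estimates for this walk [DeW15].

* The initial part stays in the quadrant with probability $O(k^{-3/4})$.
* From any point, the final part stays in the quadrant and ends at $0$ with probability $O(k^{-7/4})$.
* The whole excursion has probability of order $k^{-5/2}$.

The product of the first two, divided by the third, is bounded.

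Extend the middle steps by independent ones to a two-sided walk $S$. Its law has bounded density with respect to the unconditioned law. So, in any joint subsequential limit, Theorem 1(a) still holds, with $\eta$ the curve encoded by the limit $B$ of $S$. The increments of $B$ and $\widehat B$ agree on $I$. Hence $\eta(t)\mapsto\widehat\eta(t)$ is a conformal map $\chi:U_I\to\widehat U_I$.

By Theorem 1(a), every compact subset of $U_I$ is eventually covered by triangles whose vertices have all their times inside $kI$. These triangles also belong to the finite map. Let $\widehat y_n$ be the uniformization of the finite map. Then
$$f_n=\widehat y_n\circ y_k^{-1}\circ\chi^{-1}$$
is eventually defined and univalent near any compact subset of $\widehat U_I$. For the vertices lying over such a subset,
$$\widehat y_n(v)=f_n\big(\widehat\eta(\min T(v)/k)+o(1)\big).\tag{11}$$

By the ergodic theorem and the bounded density, the times $\min T(v)/k$ of these vertices are asymptotically equidistributed over the corresponding set of times. Each time belongs to only two vertices. So the remaining vertices have negligible mass as $\delta\to0$ and the compact set increases. In particular, the three marked vertices correspond in the limit to three independent samples from the quantum area measure.

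Let $\delta\to0$ slowly. The domains of $f_n$ then exhaust $\mathbb C$, and $f_n$ sends three points with distinct limits to $0,1,\infty$. By Montel's and Hurwitz's theorems, $f_n$ converges locally uniformly to the Möbius map sending the three sampled points to $0,1,\infty$. Together with (11), this proves Theorem 2. ∎
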